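\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Con}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\title[Open and dense nonuniform hyperbolicity]{Nonuniform hyperbolicity is $C^\infty$ open and dense among partially hyperbolic symplectic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the smooth volume-preserving, or symplectic, diffeomorphisms of a closed manifold which have a strong unstable bundle. We prove that on a $C^\infty$ open and dense set of them, the volume and every other Gibbs $u$-state have simple Lyapunov spectrum. Consequently, among the symplectic diffeomorphisms with a dominated splitting, a $C^\infty$ open and dense set has no zero exponent at almost every point. We assume no bunching, accessibility or ergodicity, and the center bundle may have any dimension.
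\end{abstract}

\maketitle

\section{Introduction}

Uniform and partial hyperbolicity survive small perturbations, but they exist only on special manifolds. Nonuniform hyperbolicity, that is, the absence of zero Lyapunov exponents, occurs on every closed manifold of dimension at least two \cite{DP}, but nothing in its definition makes it survive. How often it occurs is therefore a basic question. Let $M$ be a closed connected manifold of dimension $d\ge2$ with a normalized volume form $m$.

\begin{Con}[Pesin \cite{P}]\label{Pesin}
For $r>1$, the diffeomorphisms whose exponents are all nonzero on a set of positive volume are dense in $\Diff^r_m(M)$.
\end{Con}

Liang and Yang \cite{LY} obtained this density in the $C^1$ topology. For symplectic maps they obtained only some nonzero exponent, because the perturbation of \cite{SW,BB}, which moves the sum of the center exponents, has no symplectic analogue. On surfaces, Berger and Turaev \cite{BT} proved the $C^\infty$ approximation for maps with a non-hyperbolic periodic point.

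Density alone does not describe the typical map. For a $C^1$ generic volume-preserving diffeomorphism the Oseledets splitting is trivial or dominated \cite{BV}, and a $C^1$ generic symplectic diffeomorphism which is not Anosov has zero exponents almost everywhere \cite{BV,B}. Shub and Wilkinson \cite[Question 1a]{SW} asked whether, for a generic $C^r$ conservative map, the exponents of almost every ergodic component are either all zero or all nonzero. The volume-preserving case $r=1$ was settled in \cite{ACW}. We study what happens in high regularity, in the presence of one uniformly expanded direction.

Let $\mathcal D$ be either $\Diff^\infty_m(M)$ or, if $M$ has a symplectic form $\omega$ with associated volume $m$, the group $\Sym^\infty_\omega(M)$ of smooth symplectic diffeomorphisms. Fix $u\geq1$. Let $\mathcal P\subset\mathcal D$ be the open set of maps with a dominated splitting $TM=E^u\oplus E^{cs}$, where $E^u$ has dimension $u$ and is uniformly expanded. A \emph{Gibbs $u$-state} is an invariant probability whose conditional measures on the leaves tangent to $E^u$ are absolutely continuous. The volume is one of them. We write $\lambda_1\ge\dots\ge\lambda_d$ for the Lyapunov exponents.

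\begin{Thm}\label{Main}
There is a $C^\infty$ open and dense set $\mathcal O\subset\mathcal P$ such that, for every $g\in\mathcal O$ and every Gibbs $u$-state $\nu$ of $g$, in particular for $\nu=m$,
\[
\lambda_1(g,x)>\lambda_2(g,x)>\dots>\lambda_d(g,x)\qquad\text{for $\nu$-almost every }x .
\]
The gaps have a positive lower bound which is independent of $\nu$ and $x$, and locally uniform in $g$.
\end{Thm}

\begin{Cor}
A $C^\infty$ open and dense set of volume-preserving Anosov diffeomorphisms has simple Lyapunov spectrum. For a $C^\infty$ open and dense set of volume-preserving partially hyperbolic diffeomorphisms, at most one exponent vanishes at almost every point.
\end{Cor}

Simple gaps thus persist where there is no domination to protect them, which is the opposite of the $C^1$ picture. The proof also works in the $C^r$ topology for all integers $r\ge r_0$, where $r_0$ is constant on a $C^1$ neighborhood of each $f\in\mathcal P$.

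The closest earlier results rest on the invariance principle \cite{AV}. Marin \cite{M} proved $C^r$ density of nonuniform hyperbolicity for partially hyperbolic symplectic maps which have a two-dimensional center and a periodic point and are accessible, pinched and bunched. Liang, Marin and Yang \cite{LMY} proved openness under similar assumptions. Marin, Obata and Poletti \cite{MOP} found open sets with simple spectrum near special classes of partially hyperbolic maps. In our setting the center cocycle has no holonomies in general, and we proceed differently.

Here is the idea. We perturb $f$ once, at random, in small cells of all sizes. Such multiscale perturbations go back at least to Tsujii \cite{T}. We then show that the singular values of $Dg^n$ separate by a factor $\exp(n^{2/3})$ for one large $n$. The difficulty is that an orbit revisits the cells where the perturbation is large, so the matrices along it are not independent. We recover independence by exchanging pieces of orbit with nearly equal endpoints. After that, an estimate of the kind proved by Bednarski, DeWitt and Quas \cite{BDQ} applies.

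To pass to infinite time, for all nearby maps, we use that an iterated vector field looks like a polynomial along unstable leaves, as in Yomdin's theory \cite{Y}, whereas the slowly growing directions of the perturbed map do not. This is a nonlinear substitute for the irreducibility condition of Furstenberg and Kifer \cite{FK}. Non-polynomial behavior along unstable leaves was used by Tsujii and Zhang \cite{TZ} to prove exponential mixing.

We end with the symplectic case, where a simple spectrum contains no zero.

\begin{Thm}\label{Symplectic}
Among the maps in $\Sym^\infty_\omega(M)$ with a dominated splitting, there is a $C^\infty$ open and dense set whose elements have only nonzero Lyapunov exponents at $m$-almost every point.
\end{Thm}

So, in this class, Conjecture \ref{Pesin} holds in a stable and almost everywhere form, and the question of Shub and Wilkinson has a positive answer. We do not prove either statement in general. Our arguments need the bundle $E^u$, and in the volume-preserving case they do not exclude a single zero exponent.

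\section{Preliminary}

Put $G=\mathrm{SL}(d,\R)$ or $\mathrm{Sp}(d,\R)$ according to the case, and $O=G\cap\mathrm{SO}(d)$. An index $k$ is \emph{admissible} if $1\le k\le d-1$ in the first case and $1\le k\le d/2$ in the second. For a matrix $A$ with singular values $\sigma_1\ge\dots\ge\sigma_d$, put
\[
\varphi_k(A)=\log\|\wedge^kA\|,\qquad
\gamma_k(A)=2\varphi_k(A)-\varphi_{k-1}(A)-\varphi_{k+1}(A)=\log\frac{\sigma_k}{\sigma_{k+1}} .
\]
Let $V_k$ be $\wedge^k\R^d$ in the first case, and its primitive part in the second. This is an irreducible representation of $G$ on which $A$ has norm $\|\wedge^kA\|$. It defines a vector bundle over $M$, on which derivatives act.

\subsection{Strong unstable leaves}
Fix $f\in\mathcal P$. Take finitely many Moser, or Darboux, charts, so small that $E^u$ is almost equal to a constant subspace $E_\alpha$ in the chart $\alpha$. After a linear change, $E_\alpha$ is transverse to all coordinate hyperplanes. Cover $M$ by coordinate cubes well inside these charts, and remove from each cube the preceding ones. This gives a partition $\{M_\alpha\}$ of $M$ whose faces are transverse to $E^u$. Trivializing $TM$ over $M_\alpha$ by the chart $\alpha$, we view derivatives as elements of $G$. Using a Riemannian metric instead changes $\varphi_k$ and $\gamma_k$ by bounded amounts.

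There are $L>\theta>1$ such that, for $g$ in a $C^1$ neighborhood of $f$, all exterior powers of $Dg^{\pm1}$ have norm at most $L$ in the charts, and $\|Dg^{-n}|E^u\|\le C\theta^{-n}$. Fix an integer
\begin{equation}\label{R}
R\ge 6+4\log L/\log\theta ,
\end{equation}
and a small neighborhood $\mathcal N$ of $f$ which is bounded in the $C^{R+1}$ topology. From now on $c,C>0$ denote constants which are uniform over $\mathcal N$.

For $x\in M_\alpha$, the local unstable leaf of $x$ is a graph over $E_\alpha$. Let $\psi_{g,x}(t)$, for $t\in E_\alpha$ and $|t|\le\delta$, be the point of this leaf whose projection to $E_\alpha$ is that of $x$ plus $t$. Here $\delta$ is a small constant. Let $W(x,s)$ be the image of the ball $\{|t|\le s\}$, and let $m_{x,s}$ be the image of its normalized Lebesgue measure. The following facts are standard consequences of the graph transform and of bounded distortion; see \cite{HPS} and \cite[Chapter 11]{BDV}.

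\begin{enumerate}
\item[(U1)] The maps $\psi_{g,x}$ are bounded in $C^{R+1}$. In the sup norm they vary continuously with $g$, uniformly in $x$. The derivatives of $g^{-\tau}\circ\psi_{g,x}$ of orders $1,\dots,R$ are bounded by $C\theta^{-\tau}$.
\item[(U2)] Almost every ergodic component of a Gibbs $u$-state is a Gibbs $u$-state. For each Gibbs $u$-state $\nu$ and each $s\le\delta$,
\[
C^{-1}\nu\le\int m_{x,s}\,d\nu(x)\le C\nu .
\]
\item[(U3)] If $T$ is large and $t\ge T_1:=\lceil 2T/\log\theta\rceil$, then $g^t_*m_{x,e^{-T}}$ is at most $C$ times an average of measures $m_{x',\delta}$.
\item[(U4)] Take the flat disc through $g^{-n}x$ parallel to the subspace $E_\alpha$ of its chart, and let $\psi^n_{g,x}$ parametrize its $n$-th image near $x$ as above. The restriction of $\psi^n_{g,x}$ to $\{|t|\le s\}$ depends only on $g$ in the $Cs$-neighborhoods of $g^{-1}x,\dots,g^{-n}x$. If $x,x'$ lie in the same $M_\alpha$ and $d(x,x')\le e^{-Cn}$, then $|\psi^n_{g,x}-\psi_{g,x'}|\le Ce^{-cn}$.
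\end{enumerate}

\subsection{Products of random matrices}
Let $\mathcal U\subset G$ be the exponential of a small closed $\mathrm{Ad}(O)$-invariant ball in the Lie algebra. We write $|S|$ for Haar measure.

\begin{Lem}\label{sublevel}
For $A\in G$, a unit vector $v\in V_k$ and $t>0$,
\[
|\{U\in\mathcal U:\ |AUv|\le t\|A\|_{V_k}\}|\le Ct^c .
\]
\end{Lem}

\begin{proof}
There is a unit vector $v'$ with $|AUv|\ge\|A\|_{V_k}|\langle v',Uv\rangle|$. The functions $U\mapsto\langle v',Uv\rangle$ form a compact subset of a finite-dimensional space of analytic functions. By irreducibility, none of them is zero. Apply the sublevel estimate for such spaces \cite[Proposition 3.4]{KM}.
\end{proof}

The next lemma is a version, valid for both groups, of the gap estimate in \cite{BDQ}.

\begin{Lem}\label{gap}
Let $U_1,\dots,U_p$ be independent, each uniformly distributed on a subset of $\mathcal U$ of measure at least $\kappa$. For any $B_0,\dots,B_p\in G$ and any admissible $k$,
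\[
\EE\exp\big(-\tfrac12\gamma_k(B_pU_p\cdots B_1U_1B_0)\big)\le Ce^{-c\kappa^2p}.
\]
\end{Lem}

\begin{proof}
{\bf Step 1:} Let $\tau$ be the quasi-regular representation of $\mathrm{SL}(2,\R)$ on $L^2(\R\PP^1)$. We claim that for sets $S$ of bounded measure $s$,
\begin{equation}\label{sl2}
\Big\|\int_S\tau(h)\,dh\Big\|\le s-cs^3 .
\end{equation}
Let $v$ be a unit vector, let $w$ be the mean of $\tau(h)v$ over $S$, and write $\|w\|=1-\epsilon$. The mean of $\|\tau(h)v-w\|^2$ is at most $2\epsilon$. So $\|\tau(h)v-w\|\le2\sqrt\epsilon$ on a compact set $S'$ of measure at least $s/4$. The elements of $\Sigma=(S'^{-1}S')^l$ then move $v$ by at most $4l\sqrt\epsilon$.

Kemperman's inequality \cite{Ke} says that $|XY|\ge|X|+|Y|$ for nonempty compact subsets of a connected, noncompact, unimodular group. Hence $|\Sigma|\ge ls/4$. Since $\tau$ is weakly contained in the regular representation, the Kunze--Stein inequality \cite{KS} gives $\|\int_\Sigma\tau\|\le C|\Sigma|^{2/3}$. If $4l\sqrt\epsilon\le1$, then $\operatorname{Re}\langle\tau(h)v,v\rangle\ge1/2$ on $\Sigma$, so $|\Sigma|\le C'$. Taking $l=\lfloor4C'/s\rfloor+1$ gives $\epsilon\ge cs^2$, as claimed.

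{\bf Step 2:} Consider the flags $Q^-\subset Q\subset Q^+$ of dimensions $k-1,k,k+1$. In the symplectic case take them isotropic, except that $Q^+$ is the symplectic orthogonal of $Q^-$ when $k=d/2$. They form a circle bundle over the space of pairs $(Q^-,Q^+)$, with fiber $\PP(Q^+/Q^-)$. The Jacobian of $A$ along the fiber is
\[
J(A,Q)=|AQ^-|\,|AQ^+|\,/\,|AQ|^2,
\]
where $|AQ|$ is the volume expansion of $A$ on $Q$. For bounded Borel functions $\phi$ of the flag, let $\|\phi\|$ be the supremum of the $L^2$ norms on the fibers, and put $\pi(A)\phi=J(A,\cdot)^{1/2}\,\phi\circ A$. Each $\pi(A)$ is an isometry, and $\pi(AB)=\pi(B)\pi(A)$.

Fix a fiber. Its stabilizer contains a subgroup $H\simeq\mathrm{SL}(2,\R)$ acting on $Q^+/Q^-$ in the standard way, and these subgroups can be chosen conjugate under $O$. Disintegrate Haar measure along the cosets $UH$, with $U\in\mathcal U$. For $S\subset\mathcal U$ the slices $\{h\in H:Uh\in S\}$ have bounded measures $s_U$, and the cosets meeting $\mathcal U$ have finite total measure. By \eqref{sl2} and H\"older's inequality, $\int_S\pi(U)\phi\,dU$ has norm at most
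\[
\|\phi\|\int_{G/H}(s_U-cs_U^3)\le\|\phi\|\,(|S|-c|S|^3)
\]
on the chosen fiber. Thus $\|\EE\,\pi(U_i)\|\le1-c\kappa^2$.

{\bf Step 3:} Let $A$ be the product in the statement. By independence, $\|\EE\,\pi(A)1\|\le e^{-c\kappa^2p}$. Integrate over the flags with the $O$-invariant probability. By the Cartan decomposition, $|AQ^\pm|\ge c\|\wedge^{k\pm1}A\|$ for at least half of the flags. For those flags, $J(A,Q)\ge ce^{-\gamma_k(A)}$. The lemma follows.
\end{proof}

\subsection{A random perturbation}
A \emph{cell of level $j$} is a dyadic cube of side $2^{-j}$ in a chart $\alpha$, contained in $M_\alpha$. Its \emph{core} is the concentric cube of side $2^{-j}-4^{-j}$. Put $a_j=2^{-j^2}$, and let $\mathcal U_j$ be the exponential of the ball of radius $a_j$. To each cell $b$ of level $j\ge j_0$, with center $c_b$, attach an independent, uniformly distributed parameter
\[
\xi_b=(v,U)\in[-a_j,a_j]^d\times\mathcal U_j .
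\]
The map $z\mapsto c_b+U(z-c_b)+v$ is the time-one map of an affine vector field. Cut off its Hamiltonian, or a primitive of its contraction with $m$. The new time-one map belongs to $\mathcal D$, is supported in $b$, and equals the affine map on the core. Let $h_j$ be the product of these maps over the cells of level $j$. For every $r$ we have $\|h_j-\mathrm{id}\|_{C^r}\le C_r4^{j(r+2)}a_j$. Therefore
\[
g=g_\xi=\cdots\circ h_{j_0+1}\circ h_{j_0}\circ f
\]
is well defined, and it tends to $f$ in $\mathcal D$ as $j_0\to\infty$, uniformly in $\xi$. We fix $j_0$ so large that all $g_\xi$ lie in $\mathcal N$.

Write $g=h_{>j}\circ h_j\circ F_j$. The maps $h_{>j}$ and $F_j$ preserve volume and are uniformly bi-Lipschitz. We say that $y$ \emph{uses} a cell $b$ of level $j$, or its core, at time $t$ if $F_j(g^ty)$ lies in it. The next lemma is immediate from the construction.

\begin{Lem}\label{onecell}
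Fix all parameters except $\xi_b$, where $b$ has level $j$. Suppose that $y$ uses the core of $b$ at time $t\ge0$ and does not use $b$ at the times $0,\dots,t-1$. This condition does not depend on $\xi_b$. Let $w=h_j(F_j(g^ty))$, and let $U$ be the linear part of $\xi_b$. Then $(w,U)$ is uniformly distributed on a subset of $M\times\mathcal U$, with density at most $2^{Cj^2}$. Until $b$ is used again, the orbit is determined by $w$, and its derivative has the form $A''UA'$, where $A'$ is fixed and $A''$ is determined by $w$.
\end{Lem}

\begin{Lem}\label{cells}
For every $\xi$ and $x$, the following bounds hold for the measure $m_{x,\delta}$ and the cells of level $j$.
\begin{enumerate}
\item The points which use a given cell at time $0$, and the points which use no core at time $0$, have measure at most $C2^{-j}$.
\item For $t\ge1$, the points which use the same cell at times $0$ and $-t$ have measure at most $C2^{-j}$.
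\item Let $T$ be large, $j\ge(\log T)^2$ and $T\le t\le T^2$. Given a list of at most $T^{10}$ cells, the points which use a listed cell at each of the times $0,\dots,t-1$ have measure at most $\theta^{-t/2}$.
\end{enumerate}
The same holds if cells are enlarged, and cores are shrunk, by $4^{-j}$. By (U2), these bounds also hold for $m$, up to a constant factor.
\end{Lem}

\begin{proof}
Item (1) holds because the leaves are graphs, transverse to all the faces.

For (2), if $t\ge t_0$ with $t_0$ large, then $g^{-t}$ contracts $W(x,\delta)$ by a factor $1/2$. So the set $\{y\in W(x,\delta):d(y,g^{-t}y)\le\rho\}$ has diameter at most $C\rho$. For $t<t_0$, replace $t$ by $tt_0$ and $\rho$ by $C\rho$.

For (3), two orbits which use the same cell remain uniformly close during the next $\lfloor cj\rfloor$ steps. Prescribe the cells used at the multiples of $\lfloor cj\rfloor$. There are $e^{o(t)}$ choices. The points of $W(x,\delta)$ which obey one choice stay close for $t$ steps, so they form a set of diameter at most $C\theta^{-t}$.
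\end{proof}

\section{Two estimates on unstable leaves}

The two propositions of this section hold simultaneously on all leaves. Put
\[
T_2=T_1+\lceil(2d/\log\theta+1)T\rceil,\qquad K_1=\exp((\log T)^5).
\]

\begin{Prop}\label{spread}
For $T$ large, the following holds with probability at least $1-e^{-T}$. For every $x\in M$ and every Borel set $E$, with $e^{-T}$-neighborhood $E'$,
\[
m_{x,e^{-T}}(g^{-T_2}E)\le 1/T+K_1\,m(E').
\]
\end{Prop}

A polynomial map $P:\R^d\to V_k$ of degree less than $R$ defines a local section of the corresponding bundle, in the chart of $x$. In the next statement, $Dg^n$ acts on this bundle.

\begin{Prop}\label{poly}
For $T$ large, the following holds with probability at least $1-e^{-T}$. For every $x\in M$, every admissible $k$, every $n\in[T^2/2,T^2]$ and every such $P$ with coefficients at most $e^T$,
\[
m_{x,e^{-T}}\big\{y:\ |P(y)|\ge\tfrac14,\ \ |Dg^n(y)P(y)|\le e^{-(R-2)T}\|Dg^n(y)\|\big\}\le1/T .
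\]
\end{Prop}

\begin{proof}[The proof of Propositions \ref{spread} and \ref{poly}]
We use only the cells of level $j=\lceil(\log T)^2\rceil$. Put $s=e^{-T}$.

{\bf Step 1:} We reduce to finitely many discs. Choose in each $M_\alpha$ an $e^{-CT^3}$-dense set, with $e^{O(T^3)}$ points in all. For $x$ in this net, put $y(t)=\psi^{T^3}_{g,x}(t)$, $|t|\le s$. By (U4), every $\psi_{g,x'}$ is $Ce^{-cT^3}$-close to one of these discs. Corresponding orbits and their derivatives then remain $e^{-T^2}$-close during $T^2$ steps. So it is enough to work with these discs and slightly larger events. For the same reason, (U3) and Lemma \ref{cells} give estimates for $y(t)$ at all times between $T_1$ and $T^2$.

{\bf Step 2:} Fix $x$ in the net. Reveal the parameters of all levels other than $j$. Then follow the orbit of $x$ backwards for $T^3$ steps, and reveal the parameters of the cells within distance $Cs$ of the points $F_j(g^{-i}x)$. By (U4), this determines the disc $y(\cdot)$. Now draw $p=T^5$ independent uniform points $t_1,\dots,t_p$, one after another. After drawing $t_i$, reveal the parameters of the cells which $y(t_i)$ uses at the times $0,\dots,T^2-1$. At most $T^8$ cells are ever revealed. At each stage the unrevealed parameters are still independent and uniform.

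Consider a property of $t$ which is determined by the first $T^2$ steps of $y(t)$. Suppose that each $t_i$ has it with conditional probability at most $\epsilon$, given what was revealed before. If $X(\xi)$ is the proportion of $t$ with this property, then $\EE X^p\le\epsilon^p$. Hence
\begin{equation}\label{moment}
\PP(X>e\,\epsilon)\le e^{-T^5}.
\end{equation}
This allows a union bound over $e^{O(T^3)}$ discs and properties.

{\bf Step 3:} We prove Proposition \ref{spread}. Call $t$ \emph{regular} if, at each time in $[T_1,T_2)$, the point $y(t)$ uses the core of a cell which it uses at no other time in $[0,T_2)$. By (U3) and Lemma \ref{cells}(1,2), the irregular $t$ have proportion at most $CT^22^{-j}\le1/T$.

Let $B$ be a ball of radius $3s$ centered in a fixed $s$-net of $M$. Consider the property that $t$ is regular and $g^{T_2}y(t)\in B$. By (U3) and Lemma \ref{cells}(3), the conditional probability that $y(t_i)$ uses only revealed cells during $[T_1,T_2)$ is at most $C\theta^{-(T_2-T_1)/2}\le Cs^d$. Otherwise it uses the core of some unrevealed cell $b$ exactly once. Apply Lemma \ref{onecell}. The points $w$ whose subsequent orbit avoids $b$ and ends in $B$ form a set of volume at most $m(B)$, because the maps preserve volume. Summing over $b$ and over the time of use, we may take $\epsilon=2^{Cj^2}s^d$ in \eqref{moment}.

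Finally, $E$ is covered by at most $Cs^{-d}m(E')$ balls of radius $2s$ centered in the net. Since $2^{Cj^2}=o(K_1)$, the proposition follows.

{\bf Step 4:} We prove Proposition \ref{poly}. Take $P$ in an $e^{-RT}$-dense set of polynomials with $e^{O(T)}$ elements. Consider the property that $y=y(t)$ satisfies
\[
|P(y)|\ge1/8,\qquad|Dg^n(y)P(y)|\le e^{-(R-3)T}\|Dg^n(y)\| .
\]
By (U3) and Lemma \ref{cells}(1,2), outside an event of conditional probability $CT^82^{-j}$, the point $y(t_i)$ uses at time $T_1$ the core of an unrevealed cell, and uses this cell at no other time in $[0,n)$. Write $Dg^n(y)=A''UA'$ as in Lemma \ref{onecell}. The norms of $A'$ and $A'^{-1}$ are at most $CL^{T_1}$. By \eqref{R}, the unit vector $v$ in the direction of $A'P(y)$ satisfies
\[
|A''Uv|\le e^{-T}\|A''\| .
\]
By Lemmas \ref{sublevel} and \ref{onecell}, summed over the possible cells, this has probability at most $2^{Cj^2}e^{-cT}$. So we may take $\epsilon=T^{-2}$ in \eqref{moment}.
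\end{proof}

\section{Gaps in finite time}

\begin{Prop}\label{finite}
Put $\ell=T_2+1$, $N=\lceil\exp((\log T)^{14})\rceil$ and $n=N\ell$. With probability tending to $1$ as $T\to\infty$, for every admissible $k$,
\[
m\{x:\ \gamma_k(Dg^n(x))\le n^{2/3}\}\le\exp(-T^{1/7}).
\]
\end{Prop}

\begin{proof}
We use a \emph{fine} level $j_1=\lceil T^{1/5}\rceil$ and a \emph{coarse} level $j_2=\lceil(\log T)^6\rceil$. Put
\[
a=a_{j_1},\qquad \eta=2^{-\lceil\sqrt T\rceil},\qquad K=\exp((\log T)^{13}),\qquad\kappa=K^{-3}.
\]

{\bf Step 1:} We cut orbits into blocks. Let
\[
\Phi=F_{j_1}\circ g^{\ell-1}\circ h_{>j_1},\qquad A(y)=D\Phi(y).
\]
The \emph{block} of $y$ is the orbit of $h_{>j_1}(y)$ at the times $0,\dots,\ell-1$. Put $y_1=h_{>j_1}^{-1}(x)$, $z_i=\Phi(y_i)$, $y_{i+1}=h_{j_1}(z_i)$ and $U_i=Dh_{j_1}(z_i)$. Up to bounded factors at both ends, $Dg^n(x)$ equals
\begin{equation}\label{product}
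A(y_N)\,U_{N-1}\,A(y_{N-1})\cdots U_1\,A(y_1).
\end{equation}
We call the passage from $z_i$ to $y_{i+1}$ a \emph{junction}.

Partition $M$ into \emph{atoms}: the dyadic cubes of side $\eta$ contained in the sets $M_\alpha$, and one remaining set. Let $e(y)$ be the pair of atoms containing $y$ and $\Phi(y)$. Choose measurably a Cartan decomposition $A=o_1\exp(Z)o_2$ with $o_1,o_2\in O$, and discretize $o_1,Z,o_2$ with mesh $\eta$. The \emph{class} $o(y)$ consists of $e(y)$ and these discrete data for $A(y)$. There are at most $\exp(T^{3/4})$ classes. Two matrices of the same class satisfy
\begin{equation}\label{class}
A=uA^*v,\qquad u,v\in G,\quad\|u-I\|,\|v-I\|\le C\eta .
\end{equation}

Let $p(o)$ be the volume of the class $o$. For a coarse cell $b$, let $p(o,b)$ be the volume of the points of this class whose block uses $b$ exactly once, and in its core. Let $\bar p(o,b)$ be the mean of $p(o,b)$ over $\xi_b$, with the other parameters fixed. Let $p'(o)$ be the mean of $\bar p(o,b)$ over all coarse cells $b$, whose number we denote by $n_2$. Then $\sum_op'(o)\le1$. Define
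\[
\beta(\xi)=\sum_o\big(p(o)-Kp'(o)\big)^+ .
\]

{\bf Step 2:} We show that
\begin{equation}\label{beta}
\EE\,\beta\le\exp(-c(\log T)^6).
\end{equation}
Let $Y$ be the set of points whose block uses $\ell$ distinct coarse cores. By Lemma \ref{cells}, $m(M\setminus Y)\le C\ell^22^{-j_2}$. Outside a set of points $y$ of volume $2m(M\setminus Y)+\exp(-T^{3/4})$, the class $o=o(y)$ has volume at least $\exp(-2T^{3/4})$, and at least half of it lies in $Y$. By Lemma \ref{cells}(3), the points of $Y$ whose blocks use only cells of the block of $y$ have volume at most $C\theta^{-\ell/2}$. Hence some coarse cell $b$, \emph{not used by the block of $y$}, satisfies $p(o,b)\ge p(o)/(4n_2)$.

On the other hand, fix $b$, $y$ and all parameters but $\xi_b$. If the block of $y$ does not use $b$, then $o=o(y)$ does not depend on $\xi_b$. By Markov's inequality, $p(o,b)>n_2^2\,\bar p(o,b)$ has probability at most $n_2^{-2}$. Summing over $b$ costs $n_2^{-1}$.

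So, outside an event in $(\xi,y)$ of probability $\exp(-c(\log T)^6)$, we have $p'(o)\ge p(o)/(4n_2^4)\ge p(o)/K$. This proves \eqref{beta}.

{\bf Step 3:} Fix $\xi$ with $\beta(\xi)\le2K_1^{-3}$. We replace some of the blocks by blocks which contain a free matrix.

By Lemma \ref{onecell}, $p'$ is the distribution of the class under a measure on pairs $(\sigma,U)$, where $\sigma=(b,y,w)$. This measure has a constant density, at most $K$, on the set that carries it. The reference measure is the product of Haar measure with the natural probability on the triples $\sigma$. The matrix of the block is $A''(\sigma)UA'(\sigma)$, and its pair of atoms depends only on $\sigma$.

Keep only the pairs whose class satisfies $p/(2K)\le p'\le Kp$. The other classes have total volume at most $2\beta+1/K$. Next discard every $\sigma$ for which the remaining set of matrices $U$ has measure less than $\kappa$. This removes a mass of at most $K^{-2}$. So the classes $o$ that lose more than $p(o)/(4K)$ have total volume at most $4/K$. Let $\lambda$ be $K^{-1}$ times the measure which is left, and put $q(o)=\lambda(o)/p(o)$. Then $q\le1$, and
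\begin{equation}\label{bad}
\mathrm{Bad}=\{y:\ q(o(y))<\kappa\}\quad\text{has volume at most }K_1^{-2}.
\end{equation}

Given $y$, \emph{accept} its block with probability $q(o(y))$. In that case draw $(\sigma,U)$ from $\lambda$ conditioned on the class $o(y)$, and put $A^*=A''(\sigma)UA'(\sigma)$. Otherwise put $A^*=A(y)$. In both cases \eqref{class} relates $A(y)$ and $A^*$.

If $y$ is uniformly distributed, the law of $(\sigma,U)$ on the event of acceptance is exactly $\lambda$. Thus, given acceptance, $e(y)$ and $\sigma$, the matrix $U$ is uniform on a subset of $\mathcal U$ of measure at least $\kappa$.

{\bf Step 4:} We make the junctions independent. Define a Markov chain by taking $y_1$ uniform and $y_{i+1}=h^{(i)}(z_i)$, where the $h^{(i)}$ are independent copies of $h_{j_1}$. The map $\Phi$ is still the one given by $\xi$. For fixed $\xi$, every $y_i$ and $z_i$ has law $m$.

By Lemma \ref{cells}, outside a set of volume $Cn^22^{-j_1}$, the true orbit uses $n$ distinct fine cores. Let $b_1,\dots,b_{N-1}$ be the cells at its junctions. Exchange each $\xi_{b_i}$ with the parameter of $b_i$ in $h^{(i)}$. For each list of cells, this exchange preserves the probability. It turns the true orbit into a path of the chain with the same junction cells and the same product \eqref{product}.

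The blocks which use one of these cells have volume at most $CN\ell2^{-j_1}$, whatever the coarse parameters are. So the exchange alters $\beta$ by at most $CKN\ell2^{-j_1}\le K_1^{-3}$. We will prove that
\begin{equation}\label{goal}
\PP_{\mathrm{chain}}\big(\gamma_k\text{ of \eqref{product}}\le n^{2/3}+C\big)\le\exp(-2T^{1/6})
\end{equation}
for every $\xi$ which satisfies $\beta(\xi)\le2K_1^{-3}$ and the conclusion of Proposition \ref{spread}. It follows that
\[
(\PP\times m)\big\{\beta\le K_1^{-3},\ \gamma_k(Dg^n)\le n^{2/3}\big\}\le\exp(-T^{1/6}).
\]
Together with \eqref{beta} and Markov's inequality, this gives the proposition.

{\bf Step 5:} Fix such a $\xi$, and apply Step 3 independently to the blocks of the chain. We show that many of them are accepted.

Let $E$ be the set of points $z$ in fine cores for which $h^{(1)}(z)\in\mathrm{Bad}$ has probability at least $1/4$. For $z$ in a core, the law of $h^{(1)}(z)$ is at most $C$ times the normalized volume on the ball $B(z,Ca)$. By Fubini's theorem and \eqref{bad}, the $a$-neighborhood of $E$ has volume at most $CK_1^{-2}$.

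Condition on the first $i-2$ blocks, and suppose that $z_{i-2}$ lies in a core. Since $a\ge e^{-T}$, (U2) shows that the law of $h_{>j_1}(y_{i-1})$ is at most $C$ times an average of measures $m_{x,e^{-T}}$. By Proposition \ref{spread}, $z_{i-1}\in E$ has probability at most $C/T+C/K_1$. So, with conditional probability at least $\kappa/2$, either the $i$-th block is accepted or one of $z_{i-2},z_{i-1}$ lies in no core.

Apply this to odd $i$ and compare with a binomial variable. Outside an event of probability $e^{-c\kappa N}$, either some $z_i$ lies in no core or at least $\kappa N/8$ blocks are accepted.

{\bf Step 6:} Call the $i$-th junction \emph{central} if the atom of $z_i$ lies in the core of a fine cell $b$ and
\[
w-c_b-U(z-c_b)\in[-a,a]^d
\]
for all $z$ in the atom of $z_i$, all $w$ in the atom of $y_{i+1}$ and all $U\in\mathcal U_{j_1}$. This is a property of $e(y_i)$ and $e(y_{i+1})$. All junctions are central, except with probability $CN(2^{-j_1}+\eta/a)$.

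Condition on a sequence $e(y_1),\dots,e(y_N)$ with central junctions. The joint density of the $y_i$ and $U_i$ is then constant on a product set. So these variables are independent, each $y_i$ is uniform among the points with the prescribed $e(y_i)$, and each $U_i$ is uniform on $\mathcal U_{j_1}$.

By \eqref{class}, $A(y_i)=u_iA_i^*v_i$, where $u_i,v_i$ are independent of the junction matrices. The laws of $v_{i+1}U_iu_i$ and $U_i$ differ by at most $C\eta/a$ in total variation. So, at a cost of $CN\eta/a$ in probability and of a bounded change in $\gamma_k$, we may replace \eqref{product} by
\[
A_N^*U_{N-1}A^*_{N-1}\cdots U_1A_1^* .
\]
Condition further on the $U_i$, on the set of accepted blocks, on their data $\sigma_i$, and on the matrices of the other blocks. By Step 3, Lemma \ref{gap} applies. If at least $\kappa N/8$ blocks are accepted, then $\gamma_k\le n^{2/3}+C$ has probability at most $C\exp(n^{2/3}-c\kappa^3N)$.

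Since $\kappa^3N=n^{1-o(1)}$, the sum of all the errors is less than $\exp(-2T^{1/6})$. This proves \eqref{goal}.
\end{proof}

\section{The proof of Theorem \ref{Main}}

For an invariant probability $\nu$ of $g$, put $\Lambda_k(g,\nu)=\int(\lambda_1+\dots+\lambda_k)\,d\nu$. By subadditivity,
\begin{equation}\label{upper}
\Lambda_k(g,\nu)\le\frac1n\int\varphi_k(Dg^n)\,d\nu\qquad\text{for all }k\text{ and }n.
\end{equation}
We first prove a reverse inequality which holds on a whole neighborhood.

\begin{Prop}\label{lower}
Let $T$ be large, let $n\in[T^2/2,T^2]$, and let $g_0\in\mathcal N$ satisfy the conclusion of Proposition \ref{poly}. Then for every $g\in\mathcal N$ sufficiently $C^1$-close to $g_0$, every Gibbs $u$-state $\nu$ of $g$ and every admissible $k$,
\[
\Lambda_k(g,\nu)\ge\frac1n\int\varphi_k(Dg^n)\,d\nu-\frac CT .
\]
The constant $C$ does not depend on $T$, $g_0$, $g$ or $\nu$.
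\end{Prop}

\begin{proof}
Let $v$ be a section of the bundle associated with $V_k$. Let $\|v\|_x$ be the $C^R$ norm of $v\circ\psi_{g,x}$ on $\{|t|\le\delta\}$, in the chart of $x$, and put
\[
\zeta_v(x)=\log\big(\|v\|_x/|v(x)|\big)\ge0 .
\]
Choose a smooth section $v_0$ with $\log|v_0|\in L^1(\nu)$. By Fubini's theorem, almost every linear combination of finitely many sections which span all fibers will do. Put $v_i=g^i_*v_0$. All the functions $\log|v_i|$ and $\zeta_{v_i}$ are integrable.

{\bf Step 1:} We estimate the effect of $\tau$ iterates on $\zeta$. Choose $\tau$ so that $\Theta:=\tau R\log\theta$ lies in $[T/4,T/2]$, and put $s=C\theta^{-\tau}$.

By (U1) and the Leibniz rule, the product $Dg(g^{-1}y)\cdots Dg(g^{-\tau}y)$ has $C^R$ norm at most $CL^\tau$ along a local leaf. Indeed, differentiating its $i$-th factor gains $\theta^{-i}$. Also, $g^{-\tau}$ maps $W(g^\tau x,\delta)$ into $W(x,s)$, with derivatives bounded by $s$. The interpolation inequality on a ball of radius $s$ gives
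\[
\|g^\tau_*v\|_{g^\tau x}\le CL^\tau\Big(\sup_{W(x,s)}|v|+s^R\|v\|_x\Big).
\]
Define
\[
Z(x)=1+\frac{\sup_{W(x,s)}|v|}{|v(x)|+s^R\|v\|_x}.
\]
We have $|g^\tau_*v(g^\tau x)|\ge L^{-\tau}|v(x)|$, and $2\tau\log L\le\Theta/2$ by \eqref{R}. Therefore
\begin{equation}\label{drift}
\zeta_{g^\tau_*v}(g^\tau x)\le(\zeta_v(x)-\Theta)^++\Theta/2+\log Z(x)+C .
\end{equation}

We claim that $\int\log Z\,d\nu\le C$. Fix $x$. Let $P$ be the Taylor polynomial of degree $R-1$ of $v\circ\psi_{g,x}$ at $0$, and let $\epsilon$ be $s^R$ times the supremum of the $R$-th derivative on $\{|t|\le Cs\}$. For $y=\psi_{g,x}(t)$ with $|t|\le s$, the numerator in $Z(y)$ is at most $C(\sup_{|t'|\le s}|P(t')|+\epsilon)$. The denominator is at least $c(|P(t)|+\epsilon)$. By the sublevel estimate for polynomials of bounded degree, $\int\log Z\,dm_{x,s}\le C$. The claim now follows from (U2).

{\bf Step 2:} Put $w_i=(\zeta_{v_i}-\Theta/2)^+$. By \eqref{drift} and the invariance of $\nu$,
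\[
\int w_{i+\tau}\,d\nu\le\int w_i\,d\nu-\frac\Theta2\,\nu\{\zeta_{v_i}\ge\Theta\}+C .
\]
Summing over $i$ and using $w_i\ge0$, we get
\begin{equation}\label{tight}
\limsup_{I\to\infty}\frac1I\sum_{i<I}\nu\{\zeta_{v_i}>T/2\}\le\frac CT .
\end{equation}

{\bf Step 3:} Define the loss
\[
\Delta_i(y)=\log\frac{\|Dg^n(y)\|\,|v_i(y)|}{|Dg^n(y)v_i(y)|}\in[0,Cn].
\]
We claim that
\begin{equation}\label{loss}
\nu\{\zeta_{v_i}\le T/2,\ \Delta_i>RT\}\le C/T .
\end{equation}
Suppose that $W(x,e^{-T})$ contains a point $y_0$ with $\zeta_{v_i}(y_0)\le T/2$, and normalize $v_i$ so that $|v_i(y_0)|=1$ in the chart of $x$. Then $1/2\le|v_i|\le2$ on this disc. The parameter $t$ is an affine function of the chart coordinates. So Taylor's formula gives a polynomial $P$ on $\R^d$, of degree less than $R$ and with coefficients at most $e^T$, such that $|v_i-P|\le Ce^{-(R-1/2)T}$ on the disc. If $y=\psi_{g,x}(t)$ has $\Delta_i(y)>RT$, then
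\[
|P(y)|\ge1/3,\qquad|Dg^n(y)P(y)|\le e^{-(R-1)T}\|Dg^n(y)\| .
\]
These polynomials lie in a compact set. So, if $g$ is close enough to $g_0$, the point $\psi_{g_0,x}(t)$ belongs to the set in Proposition \ref{poly} for $g_0$. Such $t$ have proportion at most $1/T$. Now \eqref{loss} follows from (U2).

{\bf Step 4:} By \eqref{tight} and \eqref{loss}, the Ces\`aro averages of $\int\Delta_i\,d\nu$ are eventually at most $RT+Cn/T\le Cn/T$. On the other hand,
\[
\int\log|v_{i+n}|\,d\nu-\int\log|v_i|\,d\nu=\int\varphi_k(Dg^n)\,d\nu-\int\Delta_i\,d\nu,
\]
and $\limsup_i\frac1i\int\log|v_i|\,d\nu\le\Lambda_k(g,\nu)$. Averaging over $i$ finishes the proof.
\end{proof}

\begin{proof}[The proof of Theorem \ref{Main}]
It is enough to show that the arbitrarily small neighborhood $\mathcal N$ of $f$ contains a nonempty open set on which the gaps are uniformly positive.

Take $T$ large, and let $n$ be as in Proposition \ref{finite}. With positive probability, $g_0=g_\xi$ satisfies the conclusions of
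\begin{itemize}
\item Proposition \ref{finite}, with parameter $T$;
\item Proposition \ref{spread}, with parameter $n^2$;
\item Proposition \ref{poly}, with parameter $\lceil\sqrt n\,\rceil$.
\end{itemize}
Put $s=e^{-n^2}$, and let $t_*$ be the time $T_2$ which corresponds to the parameter $n^2$.

Fix an admissible $k$, and let $E=\{\gamma_k(Dg_0^n)\le n^{2/3}/2\}$. Its $s$-neighborhood is contained in $\{\gamma_k(Dg_0^n)\le n^{2/3}\}$. So Propositions \ref{spread} and \ref{finite} give, for every $x\in M$,
\[
m_{x,s}(g_0^{-t_*}E)\le n^{-2}+\exp\big(32(\log n)^5-T^{1/7}\big)\le\frac12 ,
\]
because $\log n\le2(\log T)^{14}$.

This is a statement about finitely many iterates. By (U1), for every $g$ near $g_0$ and every $x$, at least half of the points $y\in W(x,s)$ satisfy $\gamma_k(Dg^n(g^{t_*}y))\ge n^{2/3}/4$. By (U2) and invariance, every Gibbs $u$-state $\nu$ of $g$ then satisfies
\[
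\int\gamma_k(Dg^n)\,d\nu\ge c\,n^{2/3}.
\]
Apply Proposition \ref{lower} to $\Lambda_k$, and \eqref{upper} to $\Lambda_{k\pm1}$. We obtain
\[
\int(\lambda_k-\lambda_{k+1})\,d\nu=2\Lambda_k-\Lambda_{k-1}-\Lambda_{k+1}\ge c\,n^{-1/3}-Cn^{-1/2}.
\]
The constants do not depend on $n$, so the right side is positive if $T$ was chosen large enough.

The bound applies to almost every ergodic component of $\nu$, and hence it holds for $\lambda_k-\lambda_{k+1}$ at $\nu$-almost every point. In the symplectic case the remaining gaps follow from the symmetry $\lambda_{d+1-k}=-\lambda_k$.
\end{proof}

The proof uses only $R+1$ derivatives of $f$, and $R$ depends only on $L$ and $\theta$. This gives the statement about finite regularity made in the introduction, with $r_0=R+1$.

\section{The proof of Theorem \ref{Symplectic}}

\begin{proof}
A symplectic diffeomorphism with a dominated splitting is partially hyperbolic \cite{BV2}. So it belongs to the set $\mathcal P$ for some $u$. Take the union over $u$ of the sets $\mathcal O$ given by Theorem \ref{Main}. It is open and dense among the symplectic diffeomorphisms with a dominated splitting. For $g$ in this union and $m$-almost every point,
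\[
\lambda_{d/2}>\lambda_{d/2+1}=-\lambda_{d/2}.
\]
Thus the first $d/2$ exponents are positive and the others are negative.
\end{proof}

\begin{thebibliography}{BDQ}

\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson, Diffeomorphisms with positive metric entropy, Publ. Math. IH\'ES 124 (2016), 319--347.

\bibitem[AV]{AV} A. Avila, M. Viana, Extremal Lyapunov exponents: an invariance principle and applications, Invent. Math. 181 (2010).

\bibitem[BB]{BB} A. Baraviera, C. Bonatti, Removing zero Lyapunov exponents, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem[BDQ]{BDQ} S. Bednarski, J. DeWitt, A. Quas, Effective gaps between singular values of non-stationary matrix products subject to non-degenerate noise, arXiv:2507.04058.

\bibitem[BT]{BT} P. Berger, D. Turaev, On Herman's positive entropy conjecture, Adv. Math. 349 (2019).

\bibitem[B]{B} J. Bochi, $C^1$-generic symplectic diffeomorphisms: partial hyperbolicity and zero centre Lyapunov exponents, J. Inst. Math. Jussieu 9 (2010).

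\bibitem[BV]{BV} J. Bochi, M. Viana, The Lyapunov exponents of generic volume-preserving and symplectic maps, Ann. of Math. 161 (2005), 1423--1485.

\bibitem[BV2]{BV2} J. Bochi, M. Viana, Lyapunov exponents: how frequently are dynamical systems hyperbolic?, in Modern Dynamical Systems and Applications, Cambridge Univ. Press, 2004.

\bibitem[BDV]{BDV} C. Bonatti, L. D\'iaz, M. Viana, Dynamics Beyond Uniform Hyperbolicity, Springer, 2005.

\bibitem[DP]{DP} D. Dolgopyat, Ya. Pesin, Every compact manifold carries a completely hyperbolic diffeomorphism, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem[FK]{FK} H. Furstenberg, Y. Kifer, Random matrix products and measures on projective spaces, Israel J. Math. 46 (1983).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, Invariant Manifolds, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Ke]{Ke} J. H. B. Kemperman, On products of sets in a locally compact group, Fund. Math. 56 (1964).

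\bibitem[KM]{KM} D. Kleinbock, G. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, Ann. of Math. 148 (1998).

\bibitem[KS]{KS} R. Kunze, E. Stein, Uniformly bounded representations and harmonic analysis of the $2\times2$ real unimodular group, Amer. J. Math. 82 (1960).

\bibitem[LMY]{LMY} C. Liang, K. Marin, J. Yang, Lyapunov exponents of partially hyperbolic volume-preserving maps with 2-dimensional center bundle, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem[LY]{LY} C. Liang, Y. Yang, The $C^1$ density of nonuniform hyperbolicity in $C^r$ conservative diffeomorphisms, arXiv:1508.06714.

\bibitem[M]{M} K. Marin, $C^r$-density of (non-uniform) hyperbolicity in partially hyperbolic symplectic diffeomorphisms, Comment. Math. Helv. 91 (2016).

\bibitem[MOP]{MOP} K. Marin, D. Obata, M. Poletti, Simple Lyapunov spectrum of partially hyperbolic diffeomorphisms, arXiv:2507.12715.

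\bibitem[P]{P} Ya. Pesin, Existence and genericity problems for dynamical systems with nonzero Lyapunov exponents, Regul. Chaotic Dyn. 12 (2007), 476--489.

\bibitem[SW]{SW} M. Shub, A. Wilkinson, Pathological foliations and removable zero exponents, Invent. Math. 139 (2000).

\bibitem[T]{T} M. Tsujii, Physical measures for partially hyperbolic surface endomorphisms, Acta Math. 194 (2005).

\bibitem[TZ]{TZ} M. Tsujii, Z. Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, Ann. of Math. 197 (2023).

\bibitem[Y]{Y} Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
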